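\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\vir}{\mathrm{vir}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\oM}{\overline{\mathcal{M}}}
\newcommand{\DR}{\mathsf{DR}}
\newcommand{\ts}{\mathsf{t}}
\newcommand{\ctop}{c_{\mathrm{top}}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bZ}{\mathbf{Z}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}

\title{Double ramification cycles with integer coefficients, in cobordism, and in every rank}
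\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The double ramification cycle measures where a line bundle on a family of nodal curves becomes trivial. Janda, Pandharipande, Pixton, and Zvonkine calculated it in the rational Chow ring of the moduli space of stable curves.

We prove a closed formula which holds exactly in the Chow ring with integer coefficients. It lifts to algebraic cobordism, and hence to every oriented cohomology theory. The same formula applies to vector bundles of every rank and degree on all prestable curves, where it calculates the closure of the space of nonzero sections over nonsingular curves. It is a finite sum over weighted level graphs, and each summand is the residue of a product over levels and edges.

Pixton's formula is recovered by applying the result to $r$th roots and reducing modulo $r$. Further applications concern generalized theta divisors and the locus of trivial vector bundles.
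\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

\subsection{Rational and integral classes}

We work over $\CC$, and Chow groups have \emph{integer} coefficients.

Let $A=(a_1,\dots,a_n)$ be integers with sum zero. The virtual class of the space of maps to rubber $\PP^1$ with ramification $A$ pushes forward to the double ramification cycle $\DR_g(A)$. The main theorem of \cite{JPPZ} is Pixton's formula
\begin{equation}\label{pix}
\DR_g(A)=2^{-g}\,\mathsf P^g_g(A)\ \in A^g(\oM_{g,n})\otimes\Q\,.
\end{equation}
It has since been extended to target varieties \cite{JPPZ2}, to the universal Picard stack \cite{BHPSS}, and to the logarithmic Chow ring \cite{CH,HMPPS}. All of these formulas have rational coefficients and concern line bundles.

The cycle itself is defined with integer coefficients, and then it involves new classes. Over nonsingular curves, Pixton's class is a multiple of a power of a divisor. But $\DR_2(\emptyset)=\lambda_2$ is not a polynomial in divisors in Vistoli's ring \cite{Vis},
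$$A^*(\mathcal M_2)=\Z[\lambda_1,\lambda_2]/(10\lambda_1,\ 2\lambda_1^2-24\lambda_2)\,.$$
Our main result is an exact formula for the integral cycle. Its shape does not change when Chow groups are replaced by algebraic cobordism, or the line bundle by a vector bundle.

\subsection{Double ramification cycles}

\subsubsection{Notation}\label{notation}
A \emph{family} consists of a nonsingular quasi-projective scheme $S$, a flat projective morphism $\pi:C\to S$ whose fibers are nodal curves, and a vector bundle $V$ of rank $N\geq1$ on $C$. Each node $e$ of a fiber has an \'etale local equation $xy=\tau_e$. We always require \emph{transversality}: at every point of $S$, the $\tau_e$ are part of a system of local coordinates. In the introduction the fibers are connected. We write $\chi(V)$ for the Euler characteristic on a fiber, and we fix a relatively ample line bundle $\cO(1)$.

Our constructions commute with pull-back. They therefore extend by Borel approximation \cite{EG,HML} to nonsingular quotient stacks such as $\oM_{g,n}$.

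\subsubsection{Nonsingular curves}
Let $P\to S$ be the projective scheme of pairs consisting of a point $s$ and a line in $H^0(C_s,V_s)$. Let $P^\circ\subset P$ be the open set where $C_s$ is nonsingular. Call the family \emph{versal} if the map from $S$ to the stack of nodal curves with a vector bundle is smooth. Then $P^\circ$ is nonsingular of dimension $\dim S+\chi(V)-1$. The scheme $P$ usually has further components, often of larger dimension, which consist of sections vanishing on subcurves.

\begin{prop}\label{def}
There is a unique way to assign to every family a class
$$\DR(V)\in A^{1-\chi(V)}(S)$$
which commutes with pull-back of families and, for versal families, is the push-forward of the class of the closure of $P^\circ$ in $P$. For $V=\cO(\sum a_ip_i)$ over $\oM_{g,n}$, its image in the rational Chow ring is $\DR_g(A)$.
\end{prop}

The last assertion comes from \cite{BHPSS}. We call $\DR(V)$ the \emph{double ramification cycle} of $V$.

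\subsubsection{Rubber}
In Section \ref{twists} we construct a canonical compactification of $P^\circ$,
$$\epsilon:\cR(V)\to S\,.$$
It is projective over $S$ and has a virtual class in the algebraic cobordism of Levine and Morel \cite{LM}. The class
$$\DR^\Omega(V)=\epsilon_*[\cR(V)]^{\vir}\in\Omega^{1-\chi(V)}(S)$$
lifts $\DR(V)$. A cobordism class depends on the compactification. The usual space of maps to rubber is not representable over $\oM_{g,n}$, so it has no integral push-forward. For $V=\cO(\sum a_ip_i)$, the points of $\cR(V)$ are the maps to rubber with their trivial cylinders removed.

\subsection{Level graphs and strata}

\subsubsection{Level graphs}
A \emph{level structure} on a nodal curve is an ordered decomposition
$$C_s=C_1\cup\dots\cup C_k\,,\qquad k\geq1\,,$$
into nonempty subcurves without common components, together with an integer \emph{weight} $w_e\geq1$ at every node $e$ where two of the subcurves meet. The $C_i$ need not be connected, and no balancing condition is imposed. We view $C_1$ as the top level and $C_k$ as the bottom level.

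The type of a level structure is a \emph{level graph} $\Gamma$. Its vertices are the connected components of the $C_i$, and its edges are the weighted nodes. A vertex records its level, its genus, its markings if any, and the degrees of $V$ and $\cO(1)$. The \emph{trivial} graph has $k=1$.

\subsubsection{Strata}
Let $S_\Gamma$ be the scheme of fibers equipped with a level structure of type $\Gamma$. \'Etale locally on $S$, it is a disjoint union of loci $\{\tau_e=0,\ e\in \mathrm E(\Gamma)\}$. Hence $S_\Gamma$ is nonsingular, and
$$\xi_\Gamma:S_\Gamma\to S$$
is finite of codimension $|\mathrm E(\Gamma)|$. For $S=\oM_{g,n}$, the graph is stable and
$$S_\Gamma=\Big[\prod_v\oM_{\mathrm g(v),\mathrm n(v)}\Big/\Aut(\Gamma)\Big]\,.$$

An edge $e$ joining levels $i<j$ has an upper point $q_e^+\in C_i$ and a lower point $q_e^-\in C_j$. Let $T_e$ be the tensor product of the two tangent lines, and put
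$$\Psi_e=-c_1(T_e)=\psi_{q_e^+}+\psi_{q_e^-}\,.$$
On the family of curves $C_i\to S_\Gamma$ we define
\begin{equation}\label{Vi}
V_i=V|_{C_i}\Big(-\sum_{q_e^+\in C_i}w_e\,q_e^+\ +\sum_{q_e^-\in C_i}(w_e-1)\,q_e^-\Big)\,.
\end{equation}

\subsection{The formula}

\subsubsection{Chow groups}
Attach a variable $t_i$ to level $i$, and put $t_e=t_j-t_i$ for an edge joining levels $i<j$. We expand all expressions as iterated Laurent series in the region $t_1\ll\dots\ll t_k$, with Chern classes treated as nilpotent. Let $\Res$ denote the coefficient of $(t_1\cdots t_k)^{-1}$. For a virtual bundle $E$, write
$$c_t(E)=\sum_{d\geq0}c_d(E)\,t^{\rk E-d}\,.$$

\begin{theorem}\label{chow}
For every family, the following equality holds in the integral Chow ring of $S$:
$$\DR(V)=\sum_\Gamma\xi_{\Gamma*}\Res\left[\frac{\prod_{i=1}^kc_{t_i}(-R\pi_*V_i)}{\prod_{i=1}^{k-1}(t_i-t_{i+1})}
\prod_{e\in \mathrm E(\Gamma)}\frac{t_e}{\big(t_e-w_e\Psi_e\big)\big(t_e-(w_e-1)\Psi_e\big)}\right].$$
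The sum is over all level graphs, and only finitely many terms are nonzero.
\end{theorem}

The edge factor equals
$$\sum_{l\geq0}\big(w_e^{l+1}-(w_e-1)^{l+1}\big)\,\Psi_e^l\,t_e^{-l-1}\,,$$
so all coefficients are integers. Monodromy on $S_\Gamma$ may permute edges with the same levels and weight. The product is symmetric in these edges and is read through the Chern classes of the direct sum of their $T_e$.

\subsubsection{Cobordism}
Let $\ts_1,\dots,\ts_k$ be the tautological line bundles on $B\Gm^k$, with $t_i=c_1(\ts_i)$. Put $Z_e=\ts_i\otimes\ts_j^{-1}$ for an edge joining levels $i<j$. Let $\mathbb L$ be the Lazard ring, and let
$$\omega(t)=\sum_{l\geq0}[\PP^l]\,t^l\in\mathbb L[[t]]\,.$$
Using Chern classes in cobordism, we define
\begin{multline*}
\mathsf I_\Gamma=\prod_{i=1}^k\frac{\omega(t_i)}{\ctop(R\pi_*V_i\otimes\ts_i)}\ \prod_{i=1}^{k-1}\frac1{c_1(\ts_i\otimes\ts_{i+1}^{-1})}\\
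\cdot\prod_{e\in \mathrm E(\Gamma)}\frac{c_1(Z_e)}{c_1(Z_e^{-1}\otimes T_e^{w_e})\ c_1(Z_e\otimes T_e^{1-w_e})}
\end{multline*}
in $\Omega^*(S_\Gamma)((t_k))\cdots((t_1))$. Here $\ctop$ is extended multiplicatively to differences of bundles. No integer has to be inverted.

\begin{theorem}\label{cob}
For every family,
$$\DR^\Omega(V)=\sum_\Gamma\xi_{\Gamma*}\Res\,\mathsf I_\Gamma\ \in\Omega^*(S)\,,$$
and only finitely many terms are nonzero.
\end{theorem}

By the universality of $\Omega^*$, the formula holds in every oriented cohomology theory, including $K$-theory and complex cobordism. For Chow groups $\omega=1$, and we obtain Theorem \ref{chow}. Theorem \ref{ins} below allows in addition characteristic classes of the tautological bundles on $\cR(V)$. We do not treat the logarithmic refinement of \cite{HMPPS}.

\subsubsection{Earlier results}
The trivial graph contributes the Thom--Porteous class $c_{1-\chi(V)}(-R\pi_*V)$. Holmes, Kass, and Pagani \cite{HKP} obtain $\DR_g(A)$ from this class on a compactified Jacobian by pulling back along the rational Abel--Jacobi section; see also \cite{CH,Mol}. In $K$-theory, the logarithmic class is expressed in \cite{ACH} as a degeneracy class on a logarithmic alteration of $\oM_{g,n}$.

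The closest earlier work is by Abreu and Pagani \cite{AP}. They give a graph formula for the change of the Thom--Porteous class of a line bundle across one stability wall, and they point out wall-crossing as a route to the double ramification cycle. Their basic term, a product of Chern classes on two subcurves and powers of the $\Psi_e$, has the same form as our two-level terms. Theorems \ref{chow} and \ref{cob} involve no stability condition and no modification of the base.

\subsection{Basic examples}

\subsubsection{Degree 0}
Let $V=\cO$ over $\oM_{g,n}$. If $k\geq2$, the bundle $V_1$ has no sections on any fiber. Then $-R\pi_*V_1$ is a vector bundle, there is no pole in $t_1$, and the residue vanishes. The trivial graph gives $\DR(\cO)=(-1)^g\lambda_g$.

\subsubsection{Genus 1}
Let $\delta_I$ be the divisor of curves with a rational tail carrying the markings $I$, and let $a_I=\sum_{i\in I}a_i$. Only graphs with at most one edge contribute. Their evaluation in Section \ref{theta} gives
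$$\DR\Big(\cO\big(\textstyle\sum a_ip_i\big)\Big)=-\lambda_1+\displaystyle\sum_{i=1}^n\binom{a_i+1}2\psi_i-\sum_{|I|\geq2}\binom{a_I+1}2\delta_I\ \in \mathrm{Pic}(\oM_{1,n})\,.$$
For $A=(1,-1)$ we find $\psi_1-\lambda_1=\delta_{\{1,2\}}$, as expected.

\subsection{Strategy of proof}

Faber and Pandharipande \cite{FP} showed that localization \cite{GP} on the space of maps to $\PP^1$ relative to $\infty$ determines the rubber classes recursively. In \cite{JPPZ}, an orbifold point makes all but two terms of the recursion disappear. We also use such a recursion, in the form of a master space \cite{Tha}, but we keep every term. There are two steps.

\smallskip
\noindent$\bullet$ We construct a stack $\fT$ of limits of the trivial line bundle. It is a variant of the spaces of twists of Holmes \cite{Hol} and Marcus--Wise \cite{MW}, with components ordered by levels as in \cite{BCGGM,Li}. Our limits are torsion-free sheaves, and we neither normalize $\fT$ nor extract roots. As a result, $\fT$ is a local complete intersection and $\cR(V)$ is a scheme.

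\smallskip
\noindent$\bullet$ The torsion-free sheaves take the place of multiple covers of $\PP^1$. The $\CC^*$-action on the master space is then free away from the fixed locus, and all normal weights are $\pm1$. Localization therefore works over $\Z$, and in cobordism. It removes the bottom level at the cost of one residue, and iteration gives the formula.

\section{Moduli of twisted sections}\label{twists}

\subsection{Overview}
In Sections \ref{twists} and \ref{loc}, the fibers of a family may be disconnected, except in the proof of Proposition \ref{def}. Let $S^\circ\subset S$ be the dense open set over which the fibers are nonsingular.

We use the following properties of $\Omega_*$ on quasi-projective schemes \cite{LM}. There are projective push-forwards, smooth pull-backs, and nilpotent Chern class operators. The right exact localization sequence, homotopy invariance, and the projective bundle formula hold. Regular embeddings have refined Gysin maps with the same compatibilities as for Chow groups, including the excess intersection formula. Every local complete intersection (lci) scheme has a fundamental class.

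\subsection{The stack of twists}

\subsubsection{Charts}
Fix $s\in S$. Let $I$ be the set of irreducible components of $C_s$, let $m=|I|$, and let $E$ be the set of nodes joining distinct components. Choose an \'etale neighborhood $U$ of $s$ with sections $p_v$ of the smooth locus through the components $v\in I$. After shrinking $U$, the smoothing parameters define a smooth map to affine space, and the components of every fiber arise from $I$ by merging along the nodes with $\tau_e\neq0$.

Let $X^\circ=U^\circ\times(\Gm^I/\Gm)$, with homogeneous coordinates $u_v$. The coordinate $u_v$ will record the size of a section along $v$. For an ordering $v_1,\dots,v_m$ of $I$, put
$$\rho_i=u_{v_{i+1}}/u_{v_i}\,,\qquad z_e=u_{v_j}/u_{v_i}=\rho_i\cdots\rho_{j-1}\,,$$
where $e$ joins $v_i$ and $v_j$ with $i<j$. An ordering and a choice of integers $w_e\geq1$ determine a \emph{chart}: the subscheme of $U\times\Aff^{m-1}\times\Aff^{2|E|}$, with coordinates $\rho_i,\alpha_e,\beta_e$, defined by
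\begin{equation}\label{chart}
\alpha_e\beta_e=\tau_e\,,\qquad \alpha_e^{w_e-1}\beta_e^{w_e}=z_e\qquad(e\in E)\,.
\end{equation}

\begin{lemma}\label{X}
Each chart is a complete intersection which contains $X^\circ$ as a schematically dense open set. The charts glue to a reduced separated $U$-scheme $X$ with an action of $\Gm^I$.
\end{lemma}

\begin{proof}
The map $(\alpha,\beta)\mapsto\alpha^{w-1}\beta^w$ is flat. So the second set of equations defines a complete intersection in $\Aff^{m-1}\times\Aff^{2|E|}$ which is flat over $\Aff^{m-1}$. Where all $\rho_i$ are invertible, $\beta_e$ is invertible, and $\alpha_e$ is either invertible or, if $w_e=1$, a free coordinate. Thus the locus where all coordinates are invertible is schematically dense. By transversality, the chart is smooth over this scheme, and the parameters of the self-nodes are relative coordinates. Where all smoothing parameters and all $\rho_i$ are invertible, \eqref{chart} has the unique solution
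$$\alpha_e=\tau_e^{w_e}/z_e\,,\qquad\beta_e=z_e/\tau_e^{w_e-1}\,.$$
This proves the first claim.

The affine spaces with coordinates $\rho_i$ cover the Losev--Manin toric variety $\mathrm{LM}$, the closure of $\Gm^I/\Gm$ in the product of the projective lines with coordinates $u_{v'}/u_v$. For each $e$, glue the $U$-schemes $\{\alpha^{(w)}\beta^{(w)}=\tau_e\}$, $w\in\Z$, by $\beta^{(w+1)}=1/\alpha^{(w)}$. The result $B_e$ is a base change of a toric surface with an infinite fan, so it is separated. The functions $(\alpha^{(w)})^{w-1}(\beta^{(w)})^w$ define a map $B_e\to\PP^1$. The pieces with $w\geq1$ cover the preimage of $\Aff^1$, and inversion on $\PP^1$ exchanges $w$ with $1-w$. Orient each $e$, and let $X$ be the closed subscheme of $\mathrm{LM}\times\prod_UB_e$ on which these maps equal the corresponding ratios $u_{v'}/u_v$. The charts form an open cover of $X$.
\end{proof}

\subsubsection{Gluing}
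Let $Y$ be a reduced Noetherian $U$-scheme with a map from a dense open set to $X^\circ$. The map extends to $Y\to X$ if and only if the coordinates of some chart are regular near each point. Equivalently, the following hold in every strictly henselian local ring of $Y$:
\begin{enumerate}
\item[(i)] of any two $u_v$, one divides the other;
\item[(ii)] $u_{v'}/u_v$ is a unit if $p_v$ and $p_{v'}$ lie on the same component of the fiber;
\item[(iii)] if a node $e$ joins the components of $p_v$ and $p_{v'}$, then $\tau_e^{w-1}\mid u_{v'}/u_v\mid\tau_e^w$ for some $w\in\Z$.
\end{enumerate}
These conditions refer only to the collection of sections. They make sense for any finite collection of sections of the smooth locus which meets all components of all fibers. By (ii), adding a section replaces $X$ by a $\Gm$-torsor over $X$. Comparing collections through their unions, we see that the stacks $[X/\Gm^I]$ agree canonically on overlaps. They glue to a reduced lci algebraic stack
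$$\fT=\fT(C/S)\to S$$
with dense open substack $S^\circ\times B\Gm$. We call its points \emph{twists}.

A twist sorts the components of the fiber into levels. The component $v$ is above $v'$ if $u_{v'}/u_v$ vanishes, and on the same level if the ratio is a unit. A node is \emph{broken} if $\alpha_e=\beta_e=0$. A broken node joins different levels, and its weight $w_e$ does not depend on the chart.

\subsection{The twisting sheaf}

Let $K$ be the tautological line bundle on $S^\circ\times B\Gm$. The $u_v$ are nowhere vanishing sections of $K$ over $X^\circ$. We extend $\pi^*K$ to a sheaf $F$ on $C\times_S\fT$ by specifying local generators among its rational sections. At smooth points and self-nodes of $v$, the generator is $u_v$. Suppose $e$ joins $v=v_i$ to $v'=v_j$ with $i<j$, and $x,y$ are the coordinates along $v,v'$. At $e$ the generators are
\begin{equation}\label{gens}
f_1=u_v\,x^{w_e}\,,\qquad f_2=u_{v'}\,y^{1-w_e}=\beta_e\,u_v\,x^{w_e-1}\,.
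\end{equation}

\begin{lemma}\label{F}
The sheaf $F$ is well defined and flat over $\fT$. Its fibers are torsion-free of rank $1$, and they are locally free exactly away from the broken nodes. The dual $F^\vee$ is flat and commutes with base change.
\end{lemma}

\begin{proof}
The generators satisfy
\begin{equation}\label{rels}
\beta_ef_1=xf_2\,,\qquad yf_1=\alpha_ef_2\,.
\end{equation}
Hence they generate $\cO u_v$ where $x\neq0$, and $\cO u_{v'}$ where $y\neq0$. If $z_e$ is a unit times $\tau_e^l$, every chart gives $\cO u_vx^l$. Otherwise $e$ is broken, so its orientation and weight are forced. All other choices change the generators by units. Thus $F$ is well defined.

The matrix of the relations \eqref{rels} has determinant $\pm(xy-\alpha_e\beta_e)$. It is a matrix factorization of the equation of the curve, which is a nonzerodivisor on every fiber of the ambient plane. So its cokernel and the dual of its cokernel are flat over the base and commute with base change. The cokernel surjects onto $F$, and the map is an isomorphism over $X^\circ$. By flatness and Lemma \ref{X}, it is an isomorphism everywhere. The fibers can be read from \eqref{rels}.
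\end{proof}

We will need the fibers explicitly. Modulo torsion, the pull-back of $F$ to the normalization of $v$ is identified by $u_v$ with $\cO(D_v)$, for a divisor $D_v$ supported at the nodes. The multiplicities at $e$ are as follows:
\begin{equation}\label{table}
\begin{array}{c|c|c|c}
 & \text{on }v & \text{on }v' & \text{gluing parameter}\\ \hline
\alpha_e=0,\ \beta_e\neq0 & 1-w_e & w_e-1 & \beta_e\\
\alpha_e\neq0,\ \beta_e=0 & -w_e & w_e & \alpha_e\\
\alpha_e=\beta_e=0 & -w_e & w_e-1 & \text{none}
\end{array}
\end{equation}

For a section $p$ of the smooth locus, let $\cH_p=p^*F$. It is generated by $u_v$ when $p$ lies on $v$. Let $\cH$ and $\cH_{\mathrm{top}}$ be the line bundles on $\fT$ generated in each chart by $u_{v_m}$ and $u_{v_1}$. By \eqref{gens},
\begin{equation}\label{incl}
\pi^*\cH\subset F\subset\pi^*\cH_{\mathrm{top}}\,.
\end{equation}
On a fiber, the first map is nonzero exactly on the components of the bottom level, and the second exactly on those of the top level.

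\subsection{The rubber space}

Let $\cR(V)$ parameterize a twist together with a section
$$\sigma\in H^0(C_s,V\otimes F)$$
which is nonzero on every irreducible component. Since $F$ is flat, $\cR(V)$ is an open substack of an abelian cone over $\fT$. An automorphism of a twist is an element of the torus of its chart, and it acts on $F$ over each component by the corresponding scalar. Only the identity fixes $\sigma$. Hence $\cR(V)$ is a quasi-separated algebraic space.

\begin{prop}\label{proj}
The space $\cR(V)$ is a scheme, projective over $S$.
\end{prop}

\begin{proof}
\emph{Boundedness.} Embed $V$ as a subbundle of a sum of copies of a power of $\cO(1)$. We see that line subsheaves of $V$ on normalized components have degree bounded above. So $\deg D_v$ is bounded below on $\cR(V)$. By \eqref{table}, the sum of $\deg D_v$ over the first $i$ levels is at most $-\sum(w_e-1)$, where $e$ runs over the nodes leaving these levels. The weights of nodes between different levels are therefore bounded. For all other $e$, the function $z_e$ is a unit and we may take $w_e=1$. Thus $\cR(V)$ is of finite type.

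\emph{An ambient space.} For large $l$, generating sections of $\cO(l)$ give an exact sequence of vector bundles
\begin{equation}\label{res}
0\to V\to V^0\to V^1\to0
\end{equation}
with $V^0$ a sum of copies of $V(l)$. By boundedness, we may assume that $H^1(V^0\otimes F)=0$ at all points of $\cR(V)$. Let $W\subset\cR(V^0)$ be the open set where this group vanishes. It is open in a vector bundle over an open substack of $\fT$. Hence $W$ is reduced and lci, and its part $W^\circ$ over $S^\circ\times B\Gm$ is dense. The space $\cR(V)$ is closed in $\cR(V^0)$. It is the zero scheme in $W$ of the section $\theta$ of the vector bundle $\pi_*(V^1\otimes F)$ induced by $\sigma$.

\emph{Properness.} It suffices to prove that the closure of $W$ in $\cR(V^0)$ is proper over each $U$. For a quasi-separated morphism of finite type between Noetherian algebraic spaces, it is enough to check the valuative criterion on discrete valuation rings whose generic point lies in a given dense open set \cite{Stacks}. We use $W^\circ$. The generic fiber of the curve is then nonsingular. The total space is normal, and a uniformizer $\varpi$ vanishes to order $1$ along each component of the special fiber.

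Let $\nu_v$ be the order of $\sigma$ along the component which contains $p_v$. If the limit is to be nonzero on every component, we must take $u_v=\varpi^{\nu_v}$ up to units. This proves uniqueness. These values satisfy (i)--(iii), so they define a twist. The rational section $\sigma$ of $V^0\otimes F$ is then regular in codimension $1$. By Lemma \ref{F}, $F$ is Cohen--Macaulay on the surface, so $\sigma$ is regular. This proves existence.

\emph{Projectivity.} The section $\sigma$ is equivalent to a fiberwise injective map $F^\vee\to V$. We obtain a proper map from $\cR(V)$ to the relative Quot scheme of $V$. It suffices to find a line bundle which is ample on the fibers of this map.

Let $d_v$ be the degree of $\cO(1)$ on $v$. Let $J_{vv'}$ be the invertible ideal on $X$ generated by whichever of $u_v/u_{v'}$ and $u_{v'}/u_v$ is regular. The ideal
$$J=\prod_{v,v'}J_{vv'}^{\,d_vd_{v'}}$$
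is compatible with the merging of components, so it is defined on $\fT$. On $X$, its inverse is the pull-back of an ample line bundle from $\mathrm{LM}$.

Along a fiber over the Quot scheme, the pair $(F,\sigma)$ is constant. Fix bases of $F$ at the points $p_v$. They lift the fiber to $X$, injectively on points. Consider twists with the same image in $\mathrm{LM}$, the same weights, and the same row of \eqref{table} at each node. They have the same divisors $D_v$ and differ only by gluing parameters. The sheaf $F$ with its bases determines these parameters. By boundedness, the fiber is therefore quasi-finite over $\mathrm{LM}$. It is also proper, so it is finite over $\mathrm{LM}$, and $J^{-1}$ is ample on it.
\end{proof}

We define the virtual class by the refined Gysin map of $\theta$:
$$[\cR(V)]^{\vir}=\theta^![W]\in\Omega_{\dim S+\chi(V)-1}\big(\cR(V)\big)\,.$$
Any sequence \eqref{res} of vector bundles with $\cR(V)\subset W$ gives the same class. Indeed, compare two embeddings $V\to V^0$ and $V\to\widetilde V^0$ with their direct sum. Near $\cR(V)$, the new ambient space is open in the bundle $\pi_*(\widetilde V^0\otimes F)$ over $W$. The new equations consist of $\theta=0$, followed by the equations of a section of this bundle. The claim follows from the functoriality of Gysin maps.

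For a line bundle $V$ of degree $0$, the injection $\sigma:\cO\to V\otimes F$ is an isomorphism, because the Euler characteristics agree. So no node is broken. By \eqref{table}, a point of $\cR(V)$ consists of levels and of rational sections on the components, up to one scalar for each level. The sections have zeros and poles only at nodes between levels, where the orders are opposite, and they agree at the other nodes. These are the data of a map to rubber \cite{Li} without its trivial cylinders.

\subsection{Proof of Proposition \ref{def}}

Define $\DR(V)$ as the image of $\DR^\Omega(V)$ in the Chow ring.

Let $f:S'\to S$ be a map for which the pulled back family is transverse. The charts and the presentation \eqref{rels} commute with base change, so $W'=W\times_SS'$. Both $W$ and $W'$ are lci, of the same relative dimension. Hence $f^![W]=[W']$. Since Gysin maps commute, $\DR^\Omega$ commutes with pull-back.

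Suppose the family is versal. Locally in the smooth topology, $C$ is pulled back along a smooth map $S\to B$ from a versal family of curves, and the Kodaira--Spencer map
$$T_{S/B}\to H^1(\End V)$$
is surjective. The scheme $W$ is smooth over the stack of twists $\fT_B$ of $B$. The derivative of $\theta$ in the direction of $H^0(V^0\otimes F)$ has cokernel $H^1(V\otimes F)$. Up to sign, $T_{S/B}$ maps to this cokernel through the map induced by
$$\End V\to V\otimes F\,,\qquad\varphi\mapsto\varphi(\sigma)\,.$$
This map of sheaves is generically surjective on every component, so it is surjective on $H^1$. Therefore $\theta$ is a regular section and $\cR(V)$ is smooth over $\fT_B$. In particular, $\cR(V)$ is reduced, its virtual class is its fundamental class, and $P^\circ$ is nonsingular and dense in it. The second inclusion in \eqref{incl} maps $\cR(V)$ birationally onto the closure of $P^\circ$ in $P$.

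For uniqueness, embed the curves by a high power of $\cO(1)$ and present $V$ as a quotient. This maps $S$ to a quotient $[Q/G]$, where $Q$ is open in a Quot scheme over a Hilbert scheme and carries a versal family. Replace $[Q/G]$ by a Borel approximation \cite{EG}. Then $S$ is replaced by an open set in a vector bundle over $S$ whose complement has large codimension. The Chow group in question does not change, and the family is now pulled back from a versal one. Markings can be carried along.

Finally, \cite[Section 3]{BHPSS} constructs a rational operational class on the Picard stack in degree $0$. On a versal family, its value is the closure of the locus of trivial line bundles on nonsingular curves. By the preceding paragraph, it agrees with $\DR(V)$. Its value on $\cO(\sum a_ip_i)$ over $\oM_{g,n}$ is $\DR_g(A)$, by Theorem 1 and Invariances I and III of \cite{BHPSS}. \qed

\subsection{Boundary strata and normal cones}

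The twists with a single level form an open substack $S\times B\Gm\subset\fT$. On it, $F=\pi^*\cH$, and $\cH$ is the tautological line bundle $\ts$.

Let $\Delta$ be a level graph with two levels. Let $\fT_\Delta\subset\fT$ be the locus of twists with the following property: all nodes joining the bottom level $C_2$ to the rest $C_1$ of the curve are broken, and the resulting level structure has type $\Delta$. Let
$$\fT'=\fT(C_1/S_\Delta)\,,$$
with twisting sheaf $F'$ and line bundles $\cH'$ and $\cH'_p$.

\begin{lemma}\label{strat}
The locus $\fT_\Delta$ is locally closed, and $\fT_\Delta\cong\fT'\times B\Gm$. Under this isomorphism, $\cH=\ts$ and
\begin{equation}\label{split}
V\otimes F=(V_1\otimes F')\ \oplus\ (V_2\otimes\ts)\,.
\end{equation}
\end{lemma}

\begin{proof}
Take a chart centered at the image in $S$ of a point of $\fT_\Delta$, with bottom level $v_{j+1},\dots,v_m$. Shrink it so that $\rho_i\neq0$ for $i>j$. Where $\rho_j\neq0$, the bottom level has larger degree than $\Delta$ prescribes. So $\fT_\Delta$ is defined in the chart by
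\begin{equation}\label{ideal}
\rho_j=0\,,\qquad\alpha_e=\beta_e=0\quad(e\in\mathrm E(\Delta))\,.
\end{equation}
What remains of \eqref{chart} has three parts. The equations $\tau_e=0$ for $e\in\mathrm E(\Delta)$ define $S_\Delta$. The equations at the nodes of $C_1$ define a chart of $\fT'$. At the nodes of $C_2$ we have $w_e=1$, and the equations just determine $\alpha_e$ and $\beta_e$; they define a chart of the single level twists of $C_2$. These identifications preserve the ratios of the $u_v$ on each side, so they are compatible with changes of chart. Formula \eqref{split} follows from \eqref{gens}, \eqref{rels}, and the definition \eqref{Vi}.
\end{proof}

On $\fT_\Delta$, put $Z_e=\cH'_{q_e^+}\otimes\ts^{-1}$ and define the vector bundles
$$\bZ_\Delta=\bigoplus_eZ_e\,,\qquad
\bN_\Delta=(\cH'\otimes\ts^{-1})\oplus\bigoplus_e(Z_e^{-1}\otimes T_e^{w_e})\oplus\bigoplus_e(Z_e\otimes T_e^{1-w_e})\,.$$
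Along $\fT_\Delta$, the functions $z_e$ and $\tau_e$ transform as sections of $Z_e$ and $T_e$. Hence $\rho_j$, $\alpha_e$, and $\beta_e$ transform as sections of the three kinds of summands of $\bN_\Delta$.

The embedding of $\fT_\Delta$ need not be regular. The next lemma replaces the self-intersection formula.

\begin{lemma}\label{self}
Let $Y\to\fT$ be a smooth map from a quasi-projective scheme, and suppose that the preimage $\iota:Y_\Delta\to Y$ of $\fT_\Delta$ is closed. Let $c$ be a polynomial in Chern classes of bundles on $Y$. If $\iota_*\zeta=c\cap[Y]$, then
$$\ctop(\bN_\Delta)\cap\zeta=c\cdot\ctop(\bZ_\Delta)\cap[Y_\Delta]\,.$$
\end{lemma}

\begin{proof}
We deform to a weighted normal cone. Give $\alpha_e,\beta_e$ in \eqref{ideal} weight $1$. Give $\rho_j$ a positive weight $\kappa$ with $\kappa\geq2w_e$ for all $e\in\mathrm E(\Delta)$. A change of chart multiplies these functions by units and permutes the edges. So the monomials of weight at least $l$ generate a globally defined ideal $I_l$ on $Y$, cosupported on $Y_\Delta$ for $l>0$. Let
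$$\mathcal Y=\operatorname{Spec}\bigoplus_{l\in\Z}I_l\,\eta^{-l}\ \longrightarrow\ \Aff^1_\eta\,.$$
Substitute $\alpha_e=\eta\bar\alpha_e$, $\beta_e=\eta\bar\beta_e$, and $\rho_j=\eta^\kappa\bar\rho$. For $e\in\mathrm E(\Delta)$, the equations \eqref{chart} become
$$\eta^2\bar\alpha_e\bar\beta_e=\tau_e\,,\qquad\bar\alpha_e^{w_e-1}\bar\beta_e^{w_e}=\eta^{\kappa-2w_e+1}\,\bar\rho\cdot(z_e/\rho_j)\,.$$
The other equations are unchanged. The fiber at $\eta=0$ has the expected dimension. So these equations define a complete intersection which is flat over $\Aff^1$, and they are local equations for $\mathcal Y$. Hence $\mathcal Y$ is lci. Its special fiber $\mathcal Y_0$ is the zero scheme, in the total space of $\bN_\Delta$, of the regular section $(\bar\alpha_e^{w_e-1}\bar\beta_e^{w_e})_e$ of $\bZ_\Delta$.

Compose specialization to $\mathcal Y_0$, push-forward to the total space of $\bN_\Delta$, and pull-back to the zero section. We obtain a map $\Omega_*(Y)\to\Omega_*(Y_\Delta)$ which commutes with Chern classes from $Y$. It sends $[Y]$ to $\ctop(\bZ_\Delta)\cap[Y_\Delta]$. Since $Y_\Delta\times\Aff^1$ is closed in $\mathcal Y$ and specializes to the zero section, it sends $\iota_*\zeta$ to $\ctop(\bN_\Delta)\cap\zeta$.
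\end{proof}

\section{Localization analysis}\label{loc}

\subsection{Overview}

The induction requires a statement with insertions. Iterating Lemma \ref{strat} gives, for every level graph, a map
$$\iota_\Gamma:S_\Gamma\times B\Gm^k\to\fT\,.$$
Its image consists of the twists whose levels are $C_1,\dots,C_k$ and whose broken nodes are the edges of $\Gamma$, with the given weights. It satisfies
\begin{equation}\label{restr}
\iota_\Gamma^*\cH=\ts_k\,,\qquad\iota_\Gamma^*\cH_p=\ts_i\quad\text{for }p\in C_i\,.
\end{equation}
An \emph{insertion} is a formal power series over $\mathbb L$ in the Chern classes of finitely many vector bundles on $\fT$.

\begin{theorem}\label{ins}
For every family, with possibly disconnected fibers, and every insertion $\gamma$,
$$\epsilon_*\big(\gamma\cap[\cR(V)]^{\vir}\big)=\sum_\Gamma\xi_{\Gamma*}\Res\big(\iota_\Gamma^*\gamma\cdot\mathsf I_\Gamma\big)\ \in\Omega^*(S)\,.$$
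\end{theorem}

Theorem \ref{cob} is the case $\gamma=1$. We first check that the sum is finite.

\begin{lemma}\label{finite}
The residue in Theorem \ref{ins} vanishes for all but finitely many $\Gamma$.
\end{lemma}

\begin{proof}
There are finitely many graphs once the weights are forgotten, so we fix one of them. Give each $t_i$ order $1$, and give elements of the ideal generated by $\Omega^{\geq d}(S_\Gamma)$ order at least $d$. This ideal is zero for $d>\dim S$. For a bundle $E$, the class $\ctop(E\otimes\ts)$ is an invertible power series times $\sum_d(-1)^dc_d(E^\vee)t^{\rk E-d}$. Hence, for a virtual bundle $E$, all terms of $1/\ctop(E\otimes\ts)$ have order at least $-\rk E$.

Fix $i<k$. The factors of $\mathsf I_\Gamma$ which involve only $t_1,\dots,t_i$ have total order at least
$$-\sum_{l\leq i}\chi(V_l)-\text{constant}\ =\ N\sum_ew_e-\text{constant}\,,$$
where $e$ runs over the edges from levels $\leq i$ to levels $>i$. After taking residues in $t_k,\dots,t_{i+1}$, the remaining factors and the insertion give a power series in $t_1,\dots,t_i$. Its order is nonnegative. So the full residue vanishes if one of these $w_e$ is large. Every edge occurs for some $i$.
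\end{proof}

\subsection{The master space}

Let $\cZ(V)$ parameterize a twist together with
$$\sigma\in H^0(C_s,V\otimes F)\,,\qquad h\in\cH\,,$$
such that the section $(\sigma,h)$ of $(V\oplus\cO)\otimes F$ is nonzero on every component. Here we use \eqref{incl}. Thus $\sigma$ may vanish on a component only if the component is on the bottom level and $h\neq0$.

The map $\pi^*\cH\to F$ is nonzero on every fiber, so $\cZ(V)$ is closed in $\cR(V\oplus\cO)$. It is therefore projective over $S$. Let $\CC^*$ act by scaling $h$. The action comes from automorphisms of $V\oplus\cO$, so the relatively ample line bundle given by the proof of Proposition \ref{proj} is linearized.

Choose \eqref{res} so that $H^1(V^0\otimes F)=0$ on $\cZ(V)$. Let
$$M\subset\cZ(V^0)$$
be the open set where this group vanishes. Then $M$ is equivariantly quasi-projective and smooth over $\fT$. The space $\cZ(V)$ is the zero scheme of the invariant section $\theta$ of $\pi_*(V^1\otimes F)$ on $M$.

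\subsection{$\CC^*$-fixed loci}

\begin{lemma}\label{fixed}
The fixed locus of $M$ is the disjoint union of the following open and closed subsets:
\begin{enumerate}
\item[$\bullet$] $\Phi_\infty$, where $h=0$;
\item[$\bullet$] $\Phi_0$, where $\sigma=0$;
\item[$\bullet$] $\Phi_\Delta$ for each two-level graph $\Delta$, where the twist lies in $\fT_\Delta$ and $\sigma$ vanishes on $C_2$.
\end{enumerate}
All other points have trivial stabilizer.
\end{lemma}

\begin{proof}
Suppose $\lambda\neq1$ fixes a point with $h\neq0$. Then some automorphism of the twist multiplies $h$ by $\lambda$ and fixes $\sigma$. It preserves the ratios of the $u_v$ within a level, so it acts on $F$ by $\lambda$ over the whole bottom level. Hence $\sigma$ vanishes there. It acts by $1$ over every other component, since $\sigma$ is nonzero there. So $F$ is not locally free at any node between the bottom level and the rest, and the point lies in $\Phi_0$ or in some $\Phi_\Delta$.

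Conversely, scaling the $u_v$ of the bottom level moves only the coordinates in \eqref{ideal}. So all the listed points are fixed.

Each listed set is open in the fixed locus. Near $\Phi_\infty$, the section $\sigma$ is nonzero on every component. Near $\Phi_0$, there is one level and $h\neq0$. Near $\Phi_\Delta$, we have $h\neq0$, and $\sigma$ stays nonzero on every component which involves a component of $C_1$. A nearby fixed point thus has bottom level $C_2$ and satisfies \eqref{ideal}.
\end{proof}

Since $M$ is of finite type, only finitely many $\Phi_\Delta$ are nonempty. We give the fixed loci the following scheme structures.

The locus $\Phi_\infty$ is a Cartier divisor, equal to the ambient space $W$ of $\cR(V)$. The locus $\Phi_0\cong S$ is the zero section of $\pi_*(V^0\otimes F)$. By \eqref{split}, $\Phi_\Delta$ is cut out of the preimage of $\fT_\Delta$ by the second component of $\sigma$, which is a regular section. Since $h$ trivializes the factor $B\Gm$ in Lemma \ref{strat}, $\Phi_\Delta$ is open in $\cR(V^0_1)$. It is an ambient space for $\cR(V_1)$, which is its intersection with $\cZ(V)$.

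\subsection{Localization formula}

\begin{prop}\label{locf}
For every insertion $\gamma$, the following element of $\Omega^*(S)((t))$ has no pole at $t=0$:
\begin{multline}\label{three}
\epsilon_*\left(\frac{\gamma}{c_1(\cH\otimes\ts^{-1})}\cap[\cR(V)]^{\vir}\right)
+\frac{\gamma|_{S\times B\Gm}}{\ctop(R\pi_*V\otimes\ts)}\\
+\sum_\Delta\xi_{\Delta*}\epsilon_*\left(\frac{\gamma|_{\fT_\Delta}\cdot\ctop(\bZ_\Delta)}{\ctop(\bN_\Delta)\,\ctop(R\pi_*V_2\otimes\ts)}\cap[\cR(V_1)]^{\vir}\right).
\end{multline}
\end{prop}

\begin{proof}
The usual localization theorem inverts all nonzero weights and loses torsion, so we argue directly. Let $M_\ell\to\PP^\ell$ be the Borel approximation of $M$, and let $\ts=\cO_{\PP^\ell}(1)$. Concretely, $M_\ell$ is defined like $M$ over $S\times\PP^\ell$, with $h\in\cH\otimes\ts^{-1}$. It is quasi-projective and smooth over $\fT$. Where $h\neq0$, we have $\cH=\ts$, in agreement with Lemma \ref{strat}.

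Embed $M$ equivariantly in a projective space. At a point with trivial stabilizer, the differences of the weights of the nonzero coordinates generate $\Z$. So the point has an invariant neighborhood with an invertible function of weight $1$. By Lemma \ref{fixed}, a finite number $\mu$ of such neighborhoods cover the complement of the fixed locus. The bundle $\ts$ is trivial over each of them. Applying the localization sequence $\mu$ times, we obtain
\begin{equation}\label{conc}
t^\mu\cap[M_\ell]=\sum_\Phi\iota_*\zeta_\Phi\,,\qquad\zeta_\Phi\in\Omega_*(\Phi\times\PP^\ell)=\Omega_*(\Phi)[t]/(t^{\ell+1})\,,
\end{equation}
where $\Phi$ runs over the fixed loci and $\mu$ is independent of $\ell$.

Restrict \eqref{conc} to a neighborhood of $\Phi\times\PP^\ell$ which meets no other fixed locus. For $\Phi_\infty$ and $\Phi_0$, apply the self-intersection formula. For $\Phi_\Delta$, apply Lemma \ref{self}, and then the self-intersection formula inside the preimage of $\fT_\Delta$. In each case,
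\begin{equation}\label{zeta}
\ctop(\bN_\Phi)\cap\zeta_\Phi=t^\mu\,\ctop(\bZ_\Phi)\cap[\Phi\times\PP^\ell]\,,
\end{equation}
with the following bundles:
$$\begin{array}{c|c|c|c}
\Phi&\Phi_\infty&\Phi_0&\Phi_\Delta\\ \hline
\bN_\Phi&\cH\otimes\ts^{-1}&\pi_*V^0\otimes\ts&\bN_\Delta\oplus(\pi_*V^0_2\otimes\ts)\\
\bZ_\Phi&0&0&\bZ_\Delta
\end{array}$$
All weights of $\bN_\Phi$ are $\pm1$. So $\ctop(\bN_\Phi)$ becomes invertible once $t$ alone is inverted. Choose $\mu'$ such that every $t^{\mu'}/\ctop(\bN_\Phi)$ is a power series, and put $L=\mu+\mu'$. Then \eqref{conc} and \eqref{zeta} give, for every $\ell$,
$$t^L\cap[M_\ell]=\sum_\Phi\iota_*\left(\frac{t^L\,\ctop(\bZ_\Phi)}{\ctop(\bN_\Phi)}\cap[\Phi\times\PP^\ell]\right).$$

Now apply $\theta^!$. On $\Phi_\infty$ it produces $[\cR(V)]^{\vir}$. On $\Phi_0$ the section $\theta$ vanishes, so $\theta^!$ is multiplication by $\ctop(\pi_*V^1\otimes\ts)$. On $\Phi_\Delta$, the section takes values in the first summand of
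$$\pi_*(V^1_1\otimes F')\oplus(\pi_*V^1_2\otimes\ts)\,.$$
By the excess formula, $\theta^!$ produces $\ctop(\pi_*V^1_2\otimes\ts)\cap[\cR(V_1)]^{\vir}$. On $\Phi_\Delta$ we have $R\pi_*V_2=\pi_*V_2^0-\pi_*V_2^1$, and similarly for $V$ on $\Phi_0$.

Multiply by $\gamma$ and push forward to $S\times\PP^\ell$, using the projectivity of $\cZ(V)$. We find that $t^L$ times \eqref{three} is a power series which is divisible by $t^L$ modulo $t^{\ell+1}$. The claim follows by taking $\ell\geq L$.
\end{proof}

\subsection{Extracting the double ramification cycle}

We prove Theorem \ref{ins} by induction on the maximal number of irreducible components of a fiber.

The form $\omega(t)\,dt$ is the differential of the logarithm of the universal formal group law \cite{Qui}. For any line bundle $H$, we have Quillen's residue identity
\begin{equation}\label{quillen}
\Res_t\ \frac{\omega(t)}{c_1(H\otimes\ts^{-1})}=-1\,.
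\end{equation}
Indeed, $\mathbb L$ is torsion-free, so \eqref{quillen} may be checked over $\Q$. With $x=\log(t)$ and $x_0=\log(c_1(H))$, it asserts that $dx/\exp(x_0-x)$ has residue $-1$. Here $\log$ and $\exp$ are those of the formal group law.

Multiply \eqref{three} by $\omega(t)$ and take the coefficient of $t^{-1}$. By Proposition \ref{locf} and \eqref{quillen},
\begin{equation}\label{rec}
\epsilon_*\big(\gamma\cap[\cR(V)]^{\vir}\big)=\Res_t\frac{\omega(t)\,\gamma|_{S\times B\Gm}}{\ctop(R\pi_*V\otimes\ts)}+\sum_\Delta\xi_{\Delta*}\epsilon_*\big(\gamma_\Delta\cap[\cR(V_1)]^{\vir}\big)\,,
\end{equation}
where
$$\gamma_\Delta=\Res_t\ \frac{\omega(t)\cdot\gamma|_{\fT_\Delta}\cdot\ctop(\bZ_\Delta)}{\ctop(\bN_\Delta)\,\ctop(R\pi_*V_2\otimes\ts)}\,.$$
The first term on the right side of \eqref{rec} is the contribution of the trivial graph. If all fibers are irreducible, there is no $\Delta$ and we are done.

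In general, decompose the bundles on $\fT_\Delta=\fT'\times B\Gm$ by weight. The expression under the residue is then a power series in Chern classes of bundles on $\fT'$, with coefficients in $\mathbb L((t))$. Hence $\gamma_\Delta$ is an insertion on $\fT'$.

The family $(C_1\to S_\Delta,\,V_1)$ is transverse, and its fibers have fewer components. By induction, the term of $\Delta$ in \eqref{rec} is a sum over the level structures on $C_1$. A two-level structure on $C_s$, together with a structure with $k-1$ levels on its upper part, is the same as a structure $\Gamma$ with $k\geq2$ levels on $C_s$. The bundles \eqref{Vi} agree under this correspondence.

Set $t=t_k$. By \eqref{restr} on $\fT'$, the line bundle $\cH'$ restricts to $\ts_{k-1}$, and $\cH'_{q_e^+}$ restricts to $\ts_i$ when $q_e^+$ is on level $i$. So $\gamma_\Delta$ restricts to the residue in $t_k$ of $\iota_\Gamma^*\gamma$ times exactly those factors of $\mathsf I_\Gamma$ which involve $t_k$. These factors are expanded in nonnegative powers of $t_1,\dots,t_{k-1}$, as required. The induction hypothesis supplies all the other factors and residues. The sums may be rearranged by Lemma \ref{finite}.

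This proves Theorem \ref{ins}, and with it Theorems \ref{chow} and \ref{cob}. \qed

\section{A few applications}

\subsection{Pixton's formula}

We explain how the theorem \eqref{pix} of \cite{JPPZ} follows from the integrality of our formula.

Sections \ref{twists} and \ref{loc} apply also to balanced twisted curves whose nodes have the form $[\{xy=\tau_e\}/\mu_r]$. The generators \eqref{gens} are eigenvectors of $\mu_r$, so they define a sheaf on the twisted curve. The $q_e^\pm$ are orbifold points of degree $1/r$, which only rescales the estimates in Proposition \ref{proj} and Lemma \ref{finite}. The Quot scheme is that of \cite{OS}. It is projective, since the total space of the family is a nonsingular orbifold, and hence a quotient stack. Thus Theorem \ref{chow} holds with $\Psi_e$ replaced by $-c_1(T_e)=\Psi_e/r$.

Let $\phi:\oM^r\to\oM_{g,n}$ be the moduli stack of $r$th roots $\cL$ of $\cO(\sum a_ip_i)$, as in \cite[Section 1.2]{JPPZ}. The same construction over a versal family is flat and proper. It maps the locus where $\cL$ is trivial onto the locus where $\cL^r$ is trivial, with degree $1/r$. The proof of Proposition \ref{def} therefore gives
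\begin{equation}\label{root}
\DR_g(A)=r\,\phi_*\DR(\cL)\,.
\end{equation}

We need two consequences of Chiodo's formula which are established in \cite{JPPZ} independently of \eqref{pix}.
\begin{enumerate}
\item[(a)] For large $r$, the class $r\,\phi_*c_g(-R\pi_*\cL)$ is a polynomial in $r$ with constant term $2^{-g}\mathsf P_g^g(A)$. This is \cite[Proposition 5]{JPPZ}.
\item[(b)] Let $r$ be a prime, large in terms of $g,n,d$, and let the $a_i$ be any integers whose sum is divisible by $r$. Then $\phi_*c_d(-R\pi_*\cL)$ is a combination of decorated strata classes with coefficients of $r$-adic valuation at least $2g-1-2d$. Indeed, by \cite[Corollary 4]{JPPZ}, each coefficient is $r^{2g-1-h^1-2d}$ times the sum of an $r$-integral polynomial over the weightings mod $r$ of a graph. That sum is divisible by $r^{h^1}$ by \cite[Section A.3]{JPPZ}.
\end{enumerate}

Expand \eqref{root} by Theorem \ref{chow}, for a large prime $r$. The trivial graph gives the class in (a). Let $\Gamma$ be another graph, with $\nu\geq2$ vertices. After the half-edges are labeled and their monodromies are fixed, its stratum maps with degree $1$ to a product of spaces of roots \cite[Section 1.2]{JPPZ}. The residue is an \emph{integer} combination of monomials
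$$\prod_vc_{d_v}(-R\pi_*\cL_v)\ \prod_e(\Psi_e/r)^{l_e}\,,\qquad\sum_vd_v+\sum_el_e=g-|\mathrm E(\Gamma)|\,.$$
Here $\cL_v$ is the universal root at $v$, twisted by a divisor supported at the markings. By (b), the contribution of $\Gamma$ to \eqref{root} has valuation at least
$$1+\sum_v\big(2\mathrm g(v)-1\big)-2\big(g-|\mathrm E(\Gamma)|\big)=\nu-1>0\,.$$
So $\DR_g(A)-2^{-g}\mathsf P^g_g(A)$ has positive valuation at every large prime, with respect to the lattice spanned by the decorated strata classes. It is therefore zero.

\subsection{Generalized theta divisors}\label{theta}

Let the fibers be connected, and let $\chi(V)=0$. For a versal family, $\DR(V)$ is the closure of the generalized theta divisor of the nonsingular fibers.

Let $\delta$ run over the divisors of curves $C'\cup C''$ joined at one node. Label the sides so that $\chi_\delta=\chi(V|_{C'})\geq\chi(V|_{C''})$. The two Euler characteristics add up to $N$.

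\begin{prop}
In $\mathrm{Pic}(S)$, we have
$$\DR(V)=-c_1(R\pi_*V)-\sum_\delta\Big(\sum_{w\geq1}\max(\chi_\delta-Nw,\,0)\Big)\,\delta\,.$$
\end{prop}

\begin{proof}
A nontrivial graph contributes in codimension $1$ only if it has a single edge. With $\chi_1=\chi(V_1)$, its coefficient is
$$-\Res\ \frac{t_1^{-\chi_1}t_2^{\chi_1}}{(t_2-t_1)^2}=-\max(\chi_1,0)\,.$$
If $C'$ is on top, then $\chi_1=\chi_\delta-Nw$. If $C''$ is on top, then $\chi_1<0$.
\end{proof}

For $N=1$, the coefficient is $\binom{\chi_\delta}2$, which may be computed from either side. Adding the markings one at a time gives
$$c_1\big(R\pi_*\cO(\textstyle\sum a_ip_i)\big)=\lambda_1-\displaystyle\sum_i\binom{a_i+1}2\psi_i\,.$$
The genus $1$ formula of the introduction follows.

\subsection{Trivial bundles of higher rank}

Let $V$ have degree $0$ on connected curves of genus $g$, and let $p$ be a section of the smooth locus. Put $V_p=p^*V$. Let
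$$V^\sharp\subset\mathcal Hom(\pi^*V_p,\,V)$$
be the subsheaf of maps whose value along $p$ is a scalar. It is a vector bundle of rank $N^2$ with $\chi(V^\sharp)=1-gN^2$. Theorem \ref{chow} gives a formula for
$$\DR(V^\sharp)\in A^{gN^2}(S)\,.$$
For $N=1$, this class is $\DR(V)$.

\begin{prop}
Suppose $S$ is smooth over the stack of triples $(C,p,V)$. On the open set where the curve is nonsingular and $V$ is semistable, $\DR(V^\sharp)$ is the class of the locus where $V$ is trivial.
\end{prop}

\begin{proof}
A nonzero map between semistable bundles of equal slope has constant rank. So a nonzero section of $V^\sharp$ is a nonzero scalar at $p$, and it is an isomorphism. Over this open set, $\cR(V^\sharp)$ therefore represents isomorphisms $\pi^*V_p\to V$ which are the identity along $p$. It is the pull-back of the stack of trivial bundles, so it is nonsingular of codimension $gN^2$. Its virtual class is then its fundamental class.
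\end{proof}

\subsection{Relations}

Let $V$ be a line bundle of degree $d<0$ on connected curves of genus $g$. An injection $\cO\to V\otimes F$ is excluded by the Euler characteristics, so $\cR(V)$ is empty. By Theorem \ref{ins},
$$\sum_\Gamma\xi_{\Gamma*}\Res\big(\iota_\Gamma^*\gamma\cdot\mathsf I_\Gamma\big)=0$$
for every insertion $\gamma$. In the Chow ring these relations have codimension at least $g-d>g$, the range of the rational relations of \cite{CJ} and \cite{AP}. They hold with integer coefficients and in every oriented cohomology theory.

\end{document}
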